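# Sharp thresholds for symmetric critical KCM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical kinetically constrained models (KCM) on $\mathbb Z^2$ as the density $q$ of infections tends to zero. Hartarsky, Martinelli and Toninelli proved that $\log\mathbb E_\mu(\tau_0)=q^{-\alpha+o(1)}$ for the infection time $\tau_0$ when there are finitely many stable directions. Later work found this logarithm up to a constant factor, but the constant was known only for the FA-2f model. We determine it for all symmetric voracious isotropic update families, confirming a prediction of Duminil-Copin and Hartarsky, and for the anisotropic model of Gravner and Griffeath, which is unbalanced. The same asymptotics hold for the relaxation time. This is new even for FA-2f, where it proves the two-dimensional case of a conjecture of Hartarsky and Toninelli. Along the way we solve the variational problem defining the sharp constant of isotropic bootstrap percolation.

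## 1. Introduction

### 1.1. Kinetically constrained models

An *update family* $\mathcal U$ is a finite set of finite non-empty subsets of $\mathbb Z^2\setminus\{0\}$, its *rules*. We identify a configuration with its set $\omega\subset\mathbb Z^2$ of *infected* sites. Let $c_x(\omega)$ be the indicator that $x+U\subset\omega$ for some rule $U$. In the $\mathcal U$-KCM, each site $x$ is refreshed at rate $c_x(\omega)$, and is infected after a refresh with probability $q$. The product measure $\mu$ with infection density $q$ is reversible.

For the stationary process, let $\tau_0$ be the first time at which the origin is infected. The *relaxation time* $T_{\rm rel}$ is the best constant such that, for all local $f$,
$$\operatorname{Var}(f)\le T_{\rm rel}\,\mathcal D(f),\qquad \mathcal D(f)=\sum_x\mu\big(c_x\operatorname{Var}_x(f)\big).$$
The two are related by the standard bound (see [2] and [13, Section 5])
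$$\mathbb P_\mu(\tau_0>t)\le e^{-qt/T_{\rm rel}}.\tag{1.1}$$

### 1.2. $\mathcal U$-bootstrap percolation

Bootstrap percolation adds to $\omega$, at each integer time, all sites with $c_x=1$. We write $[\omega]$ for the set eventually infected. We write $\tau_0^{\rm BP}$ for the infection time of the origin when $\omega\sim\mu$.

For a direction $u$, let $\mathbb H_u=\{x\in\mathbb Z^2:\langle x,u\rangle<0\}$ and $l_u=\{x\in\mathbb Z^2:\langle x,u\rangle=0\}$. The direction is *stable* if $[\mathbb H_u]=\mathbb H_u$. Rational directions are always represented by primitive integer vectors, and we call $\langle x,u\rangle\in\mathbb Z$ the *level* of $x$.

All families below are *symmetric*: $-U\in\mathcal U$ whenever $U\in\mathcal U$. Such a family is *critical* in the sense of [5] exactly when it has finitely many stable directions, two of which are not parallel.

The *difficulty* $\alpha(u)$ is the least size of a set $H$ for which $[\mathbb H_u\cup H]\setminus\mathbb H_u$ is infinite. The minimisers are the *helping sets* for $u$. The difficulty $\alpha$ of $\mathcal U$ is the minimum, over open semicircles, of the largest $\alpha(u)$ in the semicircle. By [4], every critical family satisfies
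$$\tau_0^{\rm BP}=\exp\big(q^{-\alpha+o(1)}\big)\quad\text{w.h.p.}\tag{1.2}$$

The family is *isotropic* if $\alpha(u)\le\alpha$ for all $u$. It is *voracious* if $l_u\subset[\mathbb H_u\cup H]$ for every stable $u$ and every helping set $H$ for $u$. Every critical threshold rule with a two-dimensional convex symmetric neighbourhood is voracious [7, Proposition 1.2].

### 1.3. Main results

Hartarsky, Martinelli and Toninelli [13] showed that
$$\mathbb E_\mu(\tau_0)\le\exp\big(O(q^{-\alpha}\log^3(1/q))\big)$$
for critical families with finitely many stable directions. Together with [12, 19], this gave the exponent of $q$ for every critical family. The order of $\log\mathbb E_\mu(\tau_0)$ was then found in [10, 11]. For symmetric families it is $q^{-\alpha}$ in the isotropic case, and $q^{-\alpha}\log^2(1/q)$ in the remaining, *unbalanced*, case.

To our knowledge, the only sharp constant proved so far is that of FA-2f, where the constraint is to have two infected nearest neighbours. For that model $q\log\mathbb E_\mu(\tau_0)\to\pi^2/9$ [14].

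We now define the constant in our first theorem. Let $\mathcal U$ be symmetric and isotropic, and let $\pm u_1,\dots,\pm u_d$ be its directions of difficulty $\alpha$. Note that $d\ge2$. Fix one of them, $u$. For a set $H$ of $\alpha$ sites put
$$J(H)=\{\langle y,u\rangle: y\in\mathbb Z^2,\ H-y\text{ is a helping set for }u\}.$$
This set is finite, and it is non-empty for only finitely many translation classes of $H$ (Lemma 3.1). Take one $H$ from each such class. Retain each set $J(H)+j$, $j\in\mathbb Z$, independently with probability $1-e^{-x}$. Let $\pi_u(x,n)$ be the probability that the retained sets cover $\{1,\dots,n\}$, and set
$$h_u(x)=-\lim_{n\to\infty}\tfrac1n\log\pi_u(x,n).$$
For $\theta>0$, let $x_u(\theta)$ be the smallest minimiser of $h_u(x)+\theta x$ over $x>0$. Define
$$\lambda=\frac12\sum_{1\le i<j\le d}|\det(u_i,u_j)|\int_0^\infty x_{u_i}(\theta)\,x_{u_j}(\theta)\,d\theta\ \in(0,\infty).\tag{1.3}$$

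**Theorem 1.** *Let $\mathcal U$ be a symmetric voracious isotropic critical family of difficulty $\alpha$. Then*
$$\lim_{q\to0}q^\alpha\log\mathbb E_\mu(\tau_0)=\lim_{q\to0}q^\alpha\log T_{\rm rel}=2\lambda .$$
*Moreover, $q^\alpha\log\tau_0\to2\lambda$ and $q^\alpha\log\tau_0^{\rm BP}\to\lambda$ in probability.*

The convergence of $q^\alpha\log\tau_0^{\rm BP}$ is due to Duminil-Copin and Hartarsky [7], who extended Holroyd's theorem [16]. They express the limit as an infimum over all growth sequences of polygons, and they predict that the KCM constant is twice as large. Formula (1.3) evaluates their infimum.

For FA-2f one has $\lambda=\pi^2/18$ [16], so $q\log T_{\rm rel}\to\pi^2/9$. This is the two-dimensional case of [15, Conjecture 5.9]. As another example, the three-neighbour KCM on the triangular lattice has $d=3$, unit determinants, and the same $h_u$ as FA-2f. Its constant is therefore $2\lambda=\pi^2/3$.

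Our method also gives a sharp threshold for an unbalanced KCM.

**Theorem 2.** *Let $\mathcal U$ be the anisotropic family of [8], which consists of all three-element subsets of $\{\pm e_1,\pm2e_1,\pm e_2\}$. Then $\mathbb E_\mu(\tau_0)$, $T_{\rm rel}$ and, w.h.p., $\tau_0$ are all equal to*
$$\exp\Big(\big(\tfrac16+o(1)\big)\frac{\log^2(1/q)}{q}\Big).$$

The bootstrap percolation constant of this model is $1/12$ [6], so in both theorems $\tau_0=(\tau_0^{\rm BP})^{2+o(1)}$. Both upper bounds come from Theorem 5.1, which holds for every symmetric critical family. We do not obtain sharp constants for the other families covered by [13]; see Section 7.

### 1.4. Organisation of the paper

Section 2 describes the ideas and their sources. Section 3 collects geometric and analytic tools and treats the variational problem. The main Poincaré inequalities are in Section 4. Sections 5 and 6 prove the upper and lower bounds respectively. Section 7 lists open problems, and the Appendix contains one path argument.

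## 2. Some heuristics behind Theorems 1 and 2

Let $\rho$ be the probability that a given region of polynomial size contains a critical droplet. In bootstrap percolation the nearest droplet is at distance $\rho^{-1/2}$ and grows ballistically. In the KCM, droplets can at best diffuse, which suggests the time scale $\rho^{-1}$. To prove this, one must show that a droplet of optimal probability can move in time $\rho^{-o(1)}$.

Following [14], where the idea is traced to a suggestion of Balister, we use nested droplets. A droplet consists of a smaller droplet and a tube containing helping sets, along which the smaller droplet slides. For general families this geometry was developed in [10]. As the inner droplet advances, the helping sets in front of it are traded for their mirror images behind it. By symmetry this trade costs nothing. Three further ingredients are needed.

*The optimal shape.* Sliding builds only zonotopes, that is, Minkowski sums of segments, and their side lengths can only increase. Bootstrap percolation may grow through arbitrary polygons. We show, using an inequality for mixed areas, that zonotopes are nevertheless optimal.

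*Translations.* A droplet should still be a droplet, with reasonable probability, after translation by one step. In [10, 14] this requires delicate estimates of conditional probabilities. We keep helping sets away from the edges of the tubes, and choose the margin by the pigeonhole principle.

*The spectral gap.* The relaxation time is sensitive to atypical regions, which can be ignored when estimating $\tau_0$. We decompose the variance into martingale increments and plant a droplet next to each site. We then spread the planted droplet out along a flow of small energy. Orthogonality of the increments prevents any loss from summing over sites.

## 3. Notation and preliminaries

Throughout, $\mathcal U$ is symmetric and critical and $q$ is small. Let $\mathcal V=\bigcup_{U\in\mathcal U}U$, and let $w_0$ be an integer bounding the norms of its elements. We fix a sufficiently large integer $w=w(\mathcal U)$ and set
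$$\ell=\log(1/q),\qquad T=\lceil\ell^3\rceil,\qquad\bar r=\lceil\ell^4\rceil,\qquad L=\lceil q^{-w}\rceil,\qquad\varphi(x)=-\log(1-e^{-x}).$$
Implicit constants, and constants denoted $c>0$, never depend on $q$. We write $[A]_X$ for the closure of $A$ when only sites of $X$ may be added. Subsets of $\mathbb R^2$ are identified with their sets of lattice sites when convenient.

### 3.1. Bootstrap percolation

**Directions.** Choose pairwise non-parallel primitive vectors $v_1,\dots,v_k$ such that every element of $\mathcal V$ is parallel to one of $v_1,\dots,v_{k-1}$. Let $\widehat{\mathcal S}=\{\pm v_i^\perp:1\le i\le k\}$.

Consider an open arc of directions, none of which is orthogonal to an element of $\mathcal V$. The set of rules contained in $\mathbb H_u$ is constant on the arc. It is non-empty, because only finitely many directions are stable. Hence $\widehat{\mathcal S}$ contains all stable directions, and $\pm v_k^\perp$ are unstable. We also obtain the quasi-stability property of [5]:
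$$\text{for consecutive }u,u'\in\widehat{\mathcal S},\text{ some rule lies in }(\mathbb H_u\cup l_u)\cap(\mathbb H_{u'}\cup l_{u'}).\tag{3.1}$$

**Helping sets.** The following facts are standard (cf. [4, 7]).

**Lemma 3.1.** *(a) If $A$ is finite, then $[A]$ is covered by at most $|A|$ parallelograms, each meeting $A$, of total diameter $O(|A|)$.*

*(b) Let $u$ be stable, $A\subset\mathbb Z^2\setminus\mathbb H_u$ and $|A|\le\alpha(u)$. If $A$ is a helping set, then its diameter and its distance to $l_u$ are $O(1)$. Otherwise, $[\mathbb H_u\cup A]\setminus\mathbb H_u$ lies within distance $O(1)$ of $A$.*

*Proof.* (a) Fix two non-parallel pairs of stable directions. Parallelograms with these normals are closed under the dynamics. Start with the singletons of $A$. Whenever two parallelograms are within distance $2w_0$, replace them by the smallest one containing both. Each merger increases the total perimeter by $O(1)$, and the final union is closed.

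(b) We use induction on $|A|$. If $A$ splits into two non-empty parts that are sufficiently far apart, they do not interact, and the induction hypothesis applies. Otherwise $A$ has bounded diameter. If it is then far from $l_u$, part (a) applies. Only finitely many cases remain, up to translation along $l_u$. ∎

For $u=\pm v_i^\perp$, the *run* is the set $\{jv_i:|j|\le w_0\}$. By (3.1), the run and $\mathbb H_u$ together infect $l_u$.

The *seeds* for $u$ are the run and those helping sets $H$ with $l_u\subset[\mathbb H_u\cup H]$. We keep one helping set from each class modulo translations along $l_u$, chosen so that the seeds for $-u$ are the negatives of those for $u$. There are finitely many seeds. If $u$ is unstable, then $\varnothing$ is a seed.

**Droplets, rows and slices.** A *droplet* is a lattice translate of a zonotope $Z=\sum_{i=1}^k[0,m_i]v_i$, with integers $3\bar r\le m_i\le L$.

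Fix $v\in\{\pm v_1,\dots,\pm v_k\}$. Let $I$ be a side of $Z$ whose outer normal $u$ satisfies $\langle u,v\rangle>0$. A *row* is a segment $I+tv$, $t>0$, that contains lattice sites. The $s$-th *slice* of $Z$ in direction $v$ is
$$B_s=(Z+sv)\setminus(Z+(s-1)v).$$
Its sites are those of the $O(1)$ rows with $t\in(s-1,s]$.

Let $w\le r\le\bar r$. A row with normal $u$ is *$r$-helped* if $y+H\subset\omega$ for some seed $H$ and some site $y$ of the row at distance at least $r\|u\|$ from both of its ends. For a slice $B$ we define three increasing events.

- $\mathcal O_r(B)$: every row of $B$ is $r$-helped.
- $\mathcal W(B)$: every row of $B$ is $\bar r$-helped by a run.
- $\mathcal Y(B)$: the set $Y(B)$ is infected. Here $Y(B)$ consists of the sites of each row within distance $(w_0+1)\|u\|$ of its midpoint.

The last two events depend only on $B$ and imply $\mathcal O_r(B)$. The event $\mathcal O_r(B_s)$ depends only on $B_s\cup\dots\cup B_{s+w}$. Note that $|Y(B)|=O(1)$.

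**Lemma 3.2.** *Let $B=B_1$, and let $X$ be the set of sites outside $Z$ within distance $w$ of $B$. If $\omega\in\mathcal O_r(B)$, then $B\subset[\omega\cup Z]_X$.*

*Proof.* Let $Z_t=Z+[0,t]v$. We go in increasing order through the values $t\in(0,1]$ at which rows occur. Assume that all sites of $Z_t$ outside the rows $I+tv$ are infected, and consider one such row, helped by $y+H$.

Infecting the run centred at $y$ from $y+(\mathbb H_u\cup H)$ involves only sites within a distance of $y$ that does not depend on $w$. Those among them in $y+\mathbb H_u$ lie in the interior of $Z_t$, because $r\ge w$. So this run becomes infected.

Let $u'$ be the normal of an adjacent side, and let $U$ be the rule given by (3.1). Let $z$ be the next site of the row towards that side, and suppose it is not an endpoint. Then $z+U$ lies in $Z_t$, and meets its boundary only among the $w_0$ sites of the row preceding $z$. Thus all the rows are filled, site by site, except for their endpoints. The same rules then infect the endpoints. ∎

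### 3.2. Some KCM tools

We write $\mu_\Lambda$ and $\operatorname{Var}_\Lambda$ for the mean and variance over the sites of $\Lambda$, with the other sites fixed. The norm in $L^2(\mu)$ is $\|\cdot\|$. Set
$$c_x^Z(\omega)=c_x(\omega\cup Z),\qquad\mathcal D_\Lambda(f)=\sum_{x:\,d(x,\Lambda)\le w}\mu\big(c_x\operatorname{Var}_x(f)\big).$$
We use the Harris and BK inequalities freely. By Jensen's inequality, for any probability measure $\nu$ and event $\mathcal E$,
$$\big(\nu(f\mid\mathcal E)-\nu(f)\big)^2\le\operatorname{Var}_\nu(f)/\nu(\mathcal E).\tag{3.2}$$

The next lemma is a variant of the one-dimensional estimate of [9]. It is proved in the Appendix.

**Lemma 3.3.** *In the setting of Lemma 3.2, let $Y\subset B$ with $|Y|=O(1)$. If $g$ is local and does not depend on the sites of $Z$, then*
$$\mu\Big(\mathbf 1_{\mathcal O_r(B)}\big(g(\omega)-g(\omega\cup Y)\big)^2\Big)\le e^{O(\ell^2)}\sum_{x\in X}\mu\big(c_x^Z\operatorname{Var}_x(g)\big).$$

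### 3.3. Polygons

Let $\mathcal N$ be a symmetric set of stable directions containing two non-parallel ones. A *polygon* is a non-empty bounded intersection of closed half-planes with outer normals in $\mathcal N$.

For a polygon $D$, let $s_u(D)=\max_{x\in D}\langle x,u\rangle$. Let $m_u(D)\|u\|$ be the length, possibly zero, of its side with normal $u$. The $s_u$ are additive under Minkowski sums, and the $m_u$ are linear functions of them.

The mixed area
$$V(D,D')=\tfrac12\sum_{u\in\mathcal N}m_u(D)s_u(D')$$
is symmetric, and $V(D):=V(D,D)$ is the area. In particular $dV=\sum_um_u\,ds_u$. Taking $D'$ circumscribed about the unit disc shows that the perimeter $\operatorname{per}(D)$ is a combination of the $s_u(D)$ with positive coefficients.

We need a classical inequality:
$$\operatorname{per}(K)=\operatorname{per}(D)\quad\Longrightarrow\quad2V(K,D)-V(D)\ge V(K).\tag{3.3}$$
Indeed, the difference $\psi$ of the two support functions has mean zero on the unit circle. Wirtinger's inequality then gives $V(K)-2V(K,D)+V(D)=\frac12\int(\psi^2-\psi'^2)\le0$.

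### 3.4. The variational problem

In this subsection $\mathcal U$ is as in Theorem 1, and $\mathcal N=\{\pm u_1,\dots,\pm u_d\}$.

**Lemma 3.4.** *Let $u\in\mathcal N$.*

*(a) The function $h_u$ is well defined, continuous and non-increasing. It satisfies $\pi_u(x,n)\le e^{-nh_u(x)}$ and $c\,\varphi(x/c)\le h_u(x)\le\varphi(x)$.*

*(b) Fix $x>0$ and $b\in\mathbb N$. On each of $b$ consecutive levels take a segment with $(x+o(1))q^{-\alpha}$ sites, with corresponding ends at distance $o(q^{-\alpha})$ from each other. Consider the event that each segment contains a site $y$ with $y+H\subset\omega$ for some seed $H$ of size $\alpha$. Its probability tends to $\pi_u(x,b)$.*

*Proof.* (a) By the Harris inequality, $\pi_u(x,\cdot)$ is supermultiplicative. This gives the existence of the limit, the bound on $\pi_u$, and $h_u\le\varphi$. Distant integers are covered independently, each with probability at most $1-e^{-x/c}$. This gives the lower bound on $h_u$. Monotonicity is clear.

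For $t<1$, the model with parameter $tx$ is obtained from the one with parameter $x$ by keeping each retained set with probability at least $t$. At most $n$ sets are needed to cover $n$ integers. Hence $h_u(tx)\le h_u(x)+\log(1/t)$, which gives continuity.

(b) There are $O(q^{-\alpha})$ relevant translates of helping sets, each infected with probability $q^\alpha$. Each meets $O(1)$ others, and two distinct ones are both infected with probability at most $q^{\alpha+1}$. By Poisson approximation, the numbers of infected translates of each class at each level converge to independent Poisson variables of mean $x$. W.h.p. none of them is near the ends of the segments. ∎

Let $\sigma_u(\theta)=\min_x(h_u(x)+\theta x)$. This function is concave and increasing, with $\sigma_u'=x_u$ almost everywhere, and $x_u$ is non-increasing. Moreover $\sigma_{-u}=\sigma_u$ and $\theta x_u\le\sigma_u$. Testing $x=1/\theta$ and $x=\log(1/\theta)$ and using Lemma 3.4(a), we get
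$$\begin{aligned}\sigma_u(\theta)&=O(\log\theta),&\theta^{-O(1)}&\le x_u(\theta)\le O(\theta^{-1}\log\theta)&&(\theta\to\infty),\\ \sigma_u(\theta)&=O(\theta\log(1/\theta)),&1&\ll x_u(\theta)\le O(\log(1/\theta))&&(\theta\to0).\end{aligned}\tag{3.4}$$

Let $K_\theta$ be the centred zonotope with $m_u(K_\theta)=x_u(\theta)$ for all $u\in\mathcal N$. Then (1.3) reads
$$2\lambda=\int_0^\infty V(K_\theta)\,d\theta,$$
and the integral is finite by (3.4).

Define the translation-invariant functional
$$G(\theta,D)=\sum_u\sigma_u(\theta)s_u(D)-\theta V(D).$$
When $\theta$ is fixed and $D$ varies,
$$dG=\sum_u\big(\sigma_u(\theta)-\theta m_u\big)\,ds_u.\tag{3.5}$$
We write $\operatorname{err}(\theta)$ for any quantity that depends only on $\mathcal U$ and $\theta$ and tends to $0$ as $\theta\to0$ and as $\theta\to\infty$.

**Lemma 3.5.** *Let $0<\theta_-<\theta_+$. Let $(D_\theta)_{\theta\in[\theta_-,\theta_+]}$ be polygons, non-increasing in $\theta$, with $\operatorname{per}(D_\theta)=\operatorname{per}(K_\theta)$. As the mesh of a partition $\theta_+=\theta_0>\dots>\theta_n=\theta_-$ tends to zero, the sum*
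$$\sum_{j=1}^n\big(G(\theta_j,D_{\theta_j})-G(\theta_j,D_{\theta_{j-1}})\big)$$
*converges to a limit which is at least $2\lambda-\operatorname{err}(\theta_-)-\operatorname{err}(\theta_+)$. If $D_\theta=K_\theta$, the limit is at most $2\lambda+\operatorname{err}(\theta_-)$.*

*Proof.* We have $\partial_\theta G(\theta,D)=2V(K_\theta,D)-V(D)$. By summation by parts, the sum equals
$$G(\theta_-,D_{\theta_-})-G(\theta_+,D_{\theta_+})+\sum_{j=1}^n\int_{\theta_j}^{\theta_{j-1}}\big(2V(K_\theta,D_{\theta_{j-1}})-V(D_{\theta_{j-1}})\big)\,d\theta .$$
A monotone family has only countably many discontinuities. So the last term tends to $\int_{\theta_-}^{\theta_+}(2V(K_\theta,D_\theta)-V(D_\theta))\,d\theta$. By (3.3) the integrand is at least $V(K_\theta)$, with equality if $D_\theta=K_\theta$.

It remains to bound the boundary terms. From $\sigma_u\ge\theta x_u$, $s_u+s_{-u}\ge0$ and (3.3) we get $G(\theta,D_\theta)\ge0$. From (3.4) we get
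$$G(\theta,D_\theta)\le O(\operatorname{per}(K_\theta))\max_u\sigma_u(\theta)=\operatorname{err}(\theta).\qquad∎$$

## 4. The core of the proof

### 4.1. Roadmap

In this section $\mathcal U$ is any symmetric critical family. We define super good events on a nested sequence of droplets, and show that each event overlaps well with its translates (Lemma 4.2). Given a Poincaré inequality for one droplet, this lets us move it by one step (Lemma 4.3). Moving it along a whole tube gives the Poincaré inequality for the next droplet (Lemma 4.4).

### 4.2. Setup

A *scheme* is a sequence of droplets $Z_0\subset\dots\subset Z_n$, with $n\le\ell^2$, such that:

- $Z_0$ has all $m_i=3\bar r$, and $Z_n$ has all $m_i=L$;
- for each $a<n$, $Z_{a+1}=Z_a+[0,N]v_i$ for some $i$ and $N\in\mathbb N$ depending on $a$.

We call $Z_{a+1}\setminus Z_a=B_1\cup\dots\cup B_N$ the $a$-th *leg*. The *weight* of the scheme is
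$$\Pi=\prod_{a<n}\mu(\text{all rows of the $a$-th leg are $\bar r$-helped}).$$

Given a margin $r\in[w,\bar r]$, we attach to the $a$-th leg the event
$$\mathcal F_a=\bigcap_{1\le s\le N-w}\mathcal O_r(B_s)\ \cap\bigcap_{(N-w)_+<s\le N}\mathcal Y(B_s).$$
It depends only on that leg. The *super good* event of $Z_a$ is
$$\mathcal{SG}_a=\{Z_0\subset\omega\}\cap\mathcal F_0\cap\dots\cap\mathcal F_{a-1}.$$
Its probability is $\rho_a(r)=q^{|Z_0|}\prod_{b<a}\mu(\mathcal F_b)$. Since $|Z_0|=O(\ell^8)$, the Harris inequality gives
$$\rho_n(r)\ge e^{-O(\ell^9)}\,\Pi.\tag{4.1}$$

For a droplet $Z$ and $v\in\{\pm v_i\}$ we write
$$\Lambda=Z\cup(Z+v),\qquad B=\Lambda\setminus Z,\qquad B'=\Lambda\setminus(Z+v).$$
Thus $B$ is the first slice of $Z$ in direction $v$, and $B'$ is the first slice of $Z+v$ in direction $-v$.

### 4.3. Key step

**Theorem 4.1.** *For every scheme there is a margin $r$ such that the following holds with $Z=Z_n$, $\mathcal{SG}=\mathcal{SG}_n$ and $\Gamma=e^{O(\ell^{11})}\Pi^{-1-2/\ell}$. For every local $f$, every $x\notin Z$ within distance $w$ of $Z$, and every $v\in\{\pm v_i\}$,*
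$$\mu\big(c_x^Z\operatorname{Var}_x(\mu_Z(f\mid\mathcal{SG}))\big)\le\Gamma\,\mathcal D_Z(f),\tag{4.2}$$
$$\big\|\mu_\Lambda(f\mid\mathcal{SG}\cap\mathcal W(B))-\mu_\Lambda(f\mid(\mathcal{SG}+v)\cap\mathcal W(B'))\big\|^2\le\Gamma\,\mathcal D_\Lambda(f).\tag{4.3}$$

We begin by choosing the margin.

**Lemma 4.2** (Overlap). *There is $r\in[w,\bar r]$ such that, for all $a\le n$ and $v\in\{\pm v_i\}$,*
$$\mu\big(\mathcal{SG}_a\cap(\mathcal{SG}_a+v)\big)\ge\eta\,\rho_a(r),\qquad\text{where }\eta=e^{-O(\ell^9)}\,\Pi^{1/T}.$$

*Proof.* Consider a leg in direction $v_i$, and a row $R=I+tv_i$ of it that is parallel to $v_j$, with $w<t\le N-w$. Write $v=t'v_i+t''v_j$, where $|t'|,|t''|\le w$. Then $R+v$ is the translate by $t''v_j$ of the row $I+(t+t')v_i$ of the same leg. If the latter row is $(r+w)$-helped, then $R+v$ is $r$-helped.

Suppose that $\mathcal{SG}_a$ holds with margin $r+w$. Suppose also that $Z_0+v$ is infected, and so is $Y(B_s)+v$ for the first $w$ and last $w$ slices of each leg. Then both $\mathcal{SG}_a$ and $\mathcal{SG}_a+v$ hold with margin $r$. By the Harris inequality,
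$$\mu\big(\mathcal{SG}_a\cap(\mathcal{SG}_a+v)\big)\ge e^{-O(\ell^9)}\rho_a(r+w).$$

The product of the ratios $\rho_n(r+w)/\rho_n(r)$ over $r\in\{w,2w,\dots,Tw\}$ is at least $e^{-O(\ell^9)}\Pi$, by (4.1). Choose the $r$ with the largest ratio. Each $\mu(\mathcal F_b)$ is non-increasing in $r$, so $\rho_a(r+w)/\rho_a(r)\ge\rho_n(r+w)/\rho_n(r)$ for every $a\le n$. ∎

We fix this $r$ and drop it from the notation. Let $\gamma_a$ be the smallest $\gamma\in[1/\rho_a,\infty]$ such that, for all local $f$,
$$\mu\big(\operatorname{Var}_{Z_a}(f\mid\mathcal{SG}_a)\big)\le\gamma\,\mathcal D_{Z_a}(f).$$
Note that $\gamma_0=1/\rho_0$. Below, $\kappa$ denotes a factor $e^{O(\ell^2)}$ that may change from line to line. In particular it absorbs all volumes and bounded powers of $1/q$.

### 4.4. Moving by one step

Fix $a\le n$ and $v$, and omit the index $a$. Set
$$\begin{aligned}Pf&=\mu_Z(f\mid\mathcal{SG}),&Qf&=\mu_\Lambda(f\mid\mathcal{SG}\cap\mathcal Y(B)),\\P'f&=\mu_{Z+v}(f\mid\mathcal{SG}+v),&Q'f&=\mu_\Lambda(f\mid(\mathcal{SG}+v)\cap\mathcal Y(B')).\end{aligned}$$

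**Lemma 4.3.** *For all local $f$ and all $x\notin Z$,*
$$\mu\big(c_x^Z\operatorname{Var}_x(Pf)\big)\le\kappa\gamma\big(\mathcal D_Z(f)+\mu(c_x\operatorname{Var}_x(f))\big),\tag{4.4}$$
$$\mu\big(\mathbf 1_{\mathcal O(B)}(Pf-Qf)^2\big)+\mu\big(\mathbf 1_{\mathcal O(B')}(P'f-Q'f)^2\big)\le\kappa\gamma\,\mathcal D_\Lambda(f),\tag{4.5}$$
$$\|Qf-Q'f\|^2\le\kappa\gamma\eta^{-1}\mathcal D_\Lambda(f).\tag{4.6}$$

*Proof.* Let $g=Pf$. Let $\mathcal E$ be the event that $Z\cap(x+\mathcal V)$ is infected, and put $\tilde g=\mu_Z(f\mid\mathcal{SG}\cap\mathcal E)$. The Harris inequality gives $\mu(\mathcal E\mid\mathcal{SG})\ge q^{O(1)}$. So (3.2) yields $\|g-\tilde g\|^2\le\kappa\gamma\mathcal D_Z(f)$. On $\mathcal E$ we have $c_x^Z=c_x$, so by convexity of the variance
$$\mu\big(c_x^Z\operatorname{Var}_x(\tilde g)\big)\le\kappa\rho^{-1}\mu\big(c_x\operatorname{Var}_x(f)\big).$$
Since $\operatorname{Var}_x(g)\le2\operatorname{Var}_x(\tilde g)+2\mu_x((g-\tilde g)^2)$ and $\gamma\ge1/\rho$, this proves (4.4).

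For (4.5), put $Y=Y(B)$ and note that $Qf=\mu_B(g\mid\mathcal Y(B))$. The Poincaré inequality for the product measure on $B\setminus Y$ gives
$$\mu\big((g(\omega\cup Y)-Qf)^2\big)\le q^{-|Y|}\sum_{y\in B\setminus Y}\mu\Big(\mathbf 1_{\mathcal Y(B)}\big(g(\omega)-g(\omega\cup\{y\})\big)^2\Big).$$
Recall that $\mathcal Y(B)\subset\mathcal O(B)$. By Lemma 3.3 and (4.4), each term of this sum is at most $\kappa\gamma\mathcal D_\Lambda(f)$. The same is true of $\mu(\mathbf 1_{\mathcal O(B)}(g(\omega)-g(\omega\cup Y))^2)$. This bounds the first term of (4.5). The second term is the same quantity for the droplet $Z+v$ and the vector $-v$.

For (4.6), let $\mathcal A=\mathcal{SG}\cap\mathcal Y(B)$ and $\mathcal A'=(\mathcal{SG}+v)\cap\mathcal Y(B')$. By the law of total variance and (4.5),
$$\mu\big(\operatorname{Var}_\Lambda(f\mid\mathcal A)\big)=\mu\big(\operatorname{Var}_Z(f\mid\mathcal{SG})+(Pf-Qf)^2\bigm|\mathcal Y(B)\big)\le\kappa\gamma\,\mathcal D_\Lambda(f).$$
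The same bound holds for $\mathcal A'$. By Lemma 4.2 and the Harris inequality, both $\mu(\mathcal A'\mid\mathcal A)$ and $\mu(\mathcal A\mid\mathcal A')$ are at least $q^{O(1)}\eta$. Now use (3.2) to compare each of $Qf$ and $Q'f$ with $\mu_\Lambda(f\mid\mathcal A\cap\mathcal A')$. ∎

### 4.5. Induction step

**Lemma 4.4.** *For $a<n$ we have $\gamma_{a+1}\le\kappa\,\eta^{-1}\gamma_a/\mu(\mathcal F_a)$.*

*Proof.* We omit the index $a$. Let $\widehat Z=Z+[0,N]v$ be the next droplet. Put $Z^s=Z+sv$ and $B'_s=Z^{s-1}\setminus Z^s$. For each $0\le s\le N$ we have the partition
$$\widehat Z=B'_1\cup\dots\cup B'_s\cup Z^s\cup B_{s+1}\cup\dots\cup B_N.$$
Reflection in the centre of $\widehat Z$ preserves $\mathbb Z^2$ and maps $B_s$ to $B'_{N+1-s}$. Let $\mathcal F'$ be the image of $\mathcal F$ under this reflection. By the symmetry of the seeds, $\mathcal F'$ implies $\mathcal O(B'_s)$ for every $s$.

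Take three independent configurations:

- $\xi\sim\mu(\cdot\mid\mathcal F)$ on $\bigcup_sB_s$;
- $\xi'\sim\mu(\cdot\mid\mathcal F')$ on $\bigcup_sB'_s$;
- $\zeta\sim\mu$ outside $\widehat Z$.

Let $\omega^s$ be the configuration outside $Z^s$ that agrees with $\xi'$ on $B'_1,\dots,B'_s$, with $\xi$ on $B_{s+1},\dots,B_N$, and with $\zeta$ elsewhere. We claim that
$$\text{the density of }\omega^s\text{ with respect to }\mu\text{ is at most }q^{-O(1)}/\mu(\mathcal F).\tag{4.7}$$

To see this, let $b(t)=\mu(\bigcap_{1\le j\le t}\mathcal O(B_j))$, with $b(t)=1$ for $t\le0$. The event $\mathcal F$ implies $\bigcap_{j\le s-w}\mathcal O(B_j)$, which depends only on $B_1,\dots,B_s$. So the restriction of $\xi$ to $B_{s+1},\dots,B_N$ has density at most $b(s-w)/\mu(\mathcal F)$. By reflection, the restriction of $\xi'$ to $B'_1,\dots,B'_s$ has density at most $b(N-s-w)/\mu(\mathcal F)$.

On the other hand, $\mathcal F$ holds if $\mathcal O(B_j)$ holds for $j\le s-w$ and for $s<j\le N-w$, and $\mathcal Y(B_j)$ holds for the at most $2w$ other indices. The Harris inequality and translation invariance give
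$$\mu(\mathcal F)\ge q^{O(1)}\,b(s-w)\,b(N-s-w).$$
This proves (4.7).

Let $P_s$, $Q_s$, $Q'_s$ be the translates by $sv$ of $P$, $Q$, $Q'$. The functions $Q_sf$ and $Q'_sf$ depend only on the sites outside $Z^s\cup Z^{s+1}$, where $\omega^s$ and $\omega^{s+1}$ agree. Therefore
$$P_sf(\omega^s)-P_{s+1}f(\omega^{s+1})=(P_sf-Q_sf)(\omega^s)+(Q_sf-Q'_sf)(\omega^s)+(Q'_sf-P_{s+1}f)(\omega^{s+1}).$$
Moreover, $\omega^s\in\mathcal O(B_{s+1})$ and $\omega^{s+1}\in\mathcal O(B'_{s+1})$. Using (4.5)–(4.7) and summing over $s$, we get
$$\mathbb E\big(P_0f(\omega^0)-P_Nf(\omega^N)\big)^2\le\frac{\kappa\gamma}{\eta\,\mu(\mathcal F)}\,\mathcal D_{\widehat Z}(f).$$
Given $\zeta$, the configurations $\omega^0$ and $\omega^N$ are independent. So the left side is at least $\mu(\operatorname{Var}_{\widehat Z\setminus Z}(Pf\mid\mathcal F))$. Finally,
$$\mu\big(\operatorname{Var}_{\widehat Z}(f\mid\mathcal{SG}\cap\mathcal F)\big)=\mu\big(\operatorname{Var}_Z(f\mid\mathcal{SG})\bigm|\mathcal F\big)+\mu\big(\operatorname{Var}_{\widehat Z\setminus Z}(Pf\mid\mathcal F)\big),$$
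and the first term on the right is at most $\gamma\mathcal D_Z(f)/\mu(\mathcal F)$. ∎

*Proof of Theorem 4.1.* Lemma 4.4 gives $\gamma_n\le(\kappa/\eta)^n/\rho_n$. Since $n\le\ell^2$, (4.1) yields $\kappa\gamma_n/\eta\le\Gamma$. So (4.2) follows from (4.4).

Next, $\mu_\Lambda(f\mid\mathcal{SG}\cap\mathcal W(B))=\mu_B(Pf\mid\mathcal W(B))$, and $\mathcal Y(B)\subset\mathcal W(B)\subset\mathcal O(B)$. By Jensen's inequality and (4.5), the squared distance from this function to $Qf$ is at most $\kappa\gamma_n\mathcal D_\Lambda(f)$. The same holds for the primed quantities. Now (4.3) follows from (4.6). ∎

## 5. Proof of the upper bounds

### 5.1. From one droplet to the spectral gap

**Theorem 5.1.** *Let $\mathcal U$ be symmetric and critical. Suppose that some scheme has weight $\Pi\ge\exp(-q^{-2\alpha})$. Then*
$$T_{\rm rel}\le e^{O(\ell^{11})}\,\Pi^{-1-2/\ell}\qquad\text{and, w.h.p.,}\qquad\tau_0^{\rm BP}\le e^{O(\ell^9)}\,\Pi^{-1/2}.$$

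Let $u_0=v_k^\perp$. Order $\mathbb Z^2$ lexicographically by $(\langle x,u_0\rangle,\langle x,v_k\rangle)$, and write $x\prec\Lambda$ if $x$ precedes every site of $\Lambda$.

Expand a local function in the orthonormal product basis of $L^2(\mu)$ as $f=\sum_S\hat f(S)\chi_S$, where $S$ ranges over finite sets of sites. Put
$$\Delta_xf=\sum_{S:\,\max S=x}\hat f(S)\chi_S .$$
Then
$$\sum_x\|\Delta_xf\|^2=\operatorname{Var}(f),\qquad\|\Delta_xf\|^2\le\mu(\operatorname{Var}_x(f)),\qquad\Delta_xf=\Delta_x\mu_\Lambda(f)\ \text{ if }x\prec\Lambda.\tag{5.1}$$
Martingale decompositions of this kind were used for KCM in [18]. The following estimate will absorb our error terms.

**Lemma 5.2.** *Let $\psi$ have mean zero and depend only on a finite set $\Lambda$. Let $\psi_y$ be its translate by $y$. Then*
$$\sum_y\sum_{x\prec\Lambda+y}\|\Delta_x\mu_{\Lambda+y}(\psi_yf)\|^2\le|\Lambda|\,\|\psi\|^2\operatorname{Var}(f).$$

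*Proof.* Let $\max S\prec\Lambda+y$. The coefficient of $\chi_S$ in $\mu_{\Lambda+y}(\psi_yf)$ is $\sum_{S'}\hat\psi_y(S')\hat f(S\cup S')$, where $S'$ ranges over non-empty subsets of $\Lambda+y$. Its square is at most $\|\psi\|^2\sum_{S'}\hat f(S\cup S')^2$.

A given set can be written as $S\cup S'$ in at most one way for each $y$, and only if its maximum lies in $\Lambda+y$. So it is counted at most $|\Lambda|$ times. ∎

*Proof of Theorem 5.1.* Take $Z$, $\mathcal{SG}$ and $\Gamma$ from Theorem 4.1, and let $\rho=\mu(\mathcal{SG})$. By (4.1), $\rho\ge\exp(-2q^{-2\alpha})$. All $m_i$ equal $L$, so for every slice $B$ of $Z$,
$$1-\mu(\mathcal W(B))\le O(1)\big(1-q^{2w_0+1}\big)^{cL}\le\exp(-q^{-3\alpha}).\tag{5.2}$$

Since $-u_0$ is unstable, some rule $U$ lies in $\{y:\langle y,u_0\rangle>0\}$. Translate $Z$ so that its side with outer normal $-u_0$ lies on the line $\langle y,u_0\rangle=1$, with midpoint at bounded distance from the origin. Then $U\subset Z$ and $0\prec Z$.

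Let $P_y=\mu_{Z+y}(\cdot\mid\mathcal{SG}+y)$. Choose $v'=\pm v_1$ with $\langle v',u_0\rangle>0$, and set $y(a,b)=av_k+bv'$. For all $a,b\ge0$ we have $0\prec Z+y(a,b)$.

**The flow.** Let $M=\lceil10|Z|/\rho\rceil$. We use the Pólya urn flow [17]. For $a+b=j<M$, it sends mass
$$\frac{a+1}{(j+1)(j+2)}\ \text{ from }y(a,b)\text{ to }y(a+1,b),\qquad\frac{b+1}{(j+1)(j+2)}\ \text{ from }y(a,b)\text{ to }y(a,b+1).$$
This defines a unit flow $(\beta_e)$ from $0$ to the uniform distribution on $\{y(a,M-a):0\le a\le M\}$. Its energy satisfies $\sum_e\beta_e^2\le\sum_{j<M}(j+2)^{-1}\le q^{-O(1)}$.

Write $e^-$ and $e^+$ for the tail and head of an edge $e$. For every $x$,
$$f=P_xf-\sum_e\beta_e\big(P_{x+e^-}-P_{x+e^+}\big)f+\frac1{M+1}\sum_{a=0}^M\big(f-P_{x+y(a,M-a)}f\big).$$
Apply $\Delta_x$, take squared norms and sum over $x$. This gives $\operatorname{Var}(f)\le3(A_1+A_2+A_3)$, where $A_i$ is the contribution of the $i$-th term on the right.

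**First term.** We have $c_x^{Z+x}=1$. So (5.1) and (4.2) give
$$A_1\le\Gamma\sum_x\mathcal D_{Z+x}(f)\le q^{-O(1)}\Gamma\,\mathcal D(f).$$

**Second term.** Write $\Lambda_v=Z\cup(Z+v)$. By the Cauchy–Schwarz inequality and (5.1),
$$A_2\le q^{-O(1)}\sum_{v\in\{v_k,v'\}}\sum_y\sum_{x\prec\Lambda_v+y}\big\|\Delta_x\mu_{\Lambda_v+y}(P_yf-P_{y+v}f)\big\|^2.$$
We have $\mu_{\Lambda_v}(P_0f-P_vf)=F+\mu_{\Lambda_v}(\psi f)$. Here $F$ is the difference inside the norm in (4.3), and
$$\psi=\frac{\mathbf 1_{\mathcal{SG}}}\rho\Big(1-\frac{\mathbf 1_{\mathcal W(B)}}{\mu(\mathcal W(B))}\Big)-\frac{\mathbf 1_{\mathcal{SG}+v}}\rho\Big(1-\frac{\mathbf 1_{\mathcal W(B')}}{\mu(\mathcal W(B'))}\Big).$$
The function $\psi$ has mean zero, and (5.2) gives $\|\psi\|^2\le8\exp(-q^{-3\alpha})/\rho$. Also $\sum_x\|\Delta_xF\|^2\le\|F\|^2$. The same decomposition holds after translation by any $y$. Hence (4.3) and Lemma 5.2 give
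$$A_2\le q^{-O(1)}\Gamma\,\mathcal D(f)+o(1)\operatorname{Var}(f).$$

**Third term.** Use convexity, (5.1), and Lemma 5.2 with $\psi=1-\mathbf 1_{\mathcal{SG}}/\rho$. We obtain
$$A_3\le\frac{|Z|}{(M+1)\rho}\operatorname{Var}(f)\le\frac1{10}\operatorname{Var}(f).$$

Together, the three bounds give $T_{\rm rel}\le q^{-O(1)}\Gamma$.

**Bootstrap percolation.** Let $t=L^2\rho^{-1/2}$, and consider the points $y=y(a,b)$ with $|a|,|b|\le t$. Disjoint translates of $Z$ are independent, so w.h.p. $\mathcal{SG}+y$ occurs for one of these points. By (5.2), w.h.p. $\mathcal W$ holds for the first slices of all the droplets $Z+y$ in all directions.

By Lemma 3.2, the super good droplet is filled in time $q^{-O(1)}$. Infection then passes from each translate to the neighbouring ones in time $q^{-O(1)}$. So $Z$, and then the origin, are infected by time $tq^{-O(1)}$. We conclude using (4.1). ∎

It remains to find schemes of large weight. Define the *cost* of a row as $-\log\mu(\text{the row is }\bar r\text{-helped})$. By the Harris inequality, $\log(1/\Pi)$ is at most the total cost of all rows. Suppose that $u=\pm v_i^\perp$ has a seed of size $\alpha(u)$. Considering disjoint translates of this seed shows that
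$$\text{a row with normal }u\text{ costs at most }\varphi\big(c\,m_i\,q^{\alpha(u)}\big).\tag{5.3}$$

### 5.2. A scheme for Theorem 1

Call $m_i$ a *main side* if $\alpha(v_i^\perp)=\alpha$, and in that case write $x_i=x_{v_i^\perp}$. Fix a small $\theta_-$, a large $\theta_+$, and a partition $(\theta_j)$ as in Lemma 3.5. The scheme has four stages and $O(\ell)$ legs.

**Stage 1.** Raise every $m_i$ to $\lceil q^{1/2-\alpha}\rceil$. By (5.3) this costs $O(\ell q^{1/2-\alpha})$. From now on, a row whose normal has difficulty less than $\alpha$ costs at most $\varphi(cq^{-1/2})$. There are $O(L)$ such rows, so their total cost is $o(1)$.

**Stage 2.** In successive rounds, double each main side in turn, capping $m_i$ at $\lfloor x_i(\theta_+)q^{-\alpha}\rfloor$. A round in which the uncapped sides equal $m$ has $O(m)$ rows. By (5.3) and (3.4), each costs at most $\varphi(cmq^\alpha)+O(\log\theta_+)$. Summing over the dyadic values $m\le O(\theta_+^{-1}\log\theta_+)q^{-\alpha}$ gives a cost of at most $\operatorname{err}(\theta_+)q^{-\alpha}$.

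**Stage 3.** In round $j$, raise each main side in turn to $\lfloor x_i(\theta_j)q^{-\alpha}\rfloor$.

Split the rows with a given normal $u\in\mathcal N$ in a leg into groups of $b$ consecutive ones. Apply Lemma 3.4(b) to each group, combine the groups by the Harris inequality, and let $b\to\infty$. The contribution of this stage to $\log(1/\Pi)$ is then at most
$$q^{-\alpha}\Big(\int\sum_{u\in\mathcal N}h_u(m_u)\,ds_u+o(1)\Big).$$
The integral is taken along the path of zonotopes generated by the main sides, rescaled by $q^\alpha$.

While a side is being lengthened, its own $s_u$ does not change. So whenever $ds_u\neq0$ in round $j$, we have $m_u\in\{x_u(\theta_{j-1}),x_u(\theta_j)\}$. In both cases
$$h_u(m_u)\le\sigma_u(\theta_{j-1})-\theta_jm_u .$$
By (3.5) and the continuity of $\sigma_u$, the integral is at most
$$\sum_j\big(G(\theta_j,K_{\theta_j})-G(\theta_j,K_{\theta_{j-1}})\big)$$
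plus an error that vanishes with the mesh. By Lemma 3.5, it is at most $2\lambda+\operatorname{err}(\theta_-)$ for a fine enough partition.

**Stage 4.** In each round, let $m$ be the smallest main side, and raise every main side that is below $\min(2m,L)$ to this value. The round costs $O(m)\varphi(cmq^\alpha)$. Since $x_i(\theta_-)\to\infty$ as $\theta_-\to0$, the total cost is at most $\operatorname{err}(\theta_-)q^{-\alpha}$. Finally raise the remaining sides to $L$, at cost $o(1)$.

Letting $\theta_-\to0$ and $\theta_+\to\infty$ and applying Theorem 5.1, we obtain
$$q^\alpha\log T_{\rm rel}\le2\lambda+o(1),\qquad q^\alpha\log\tau_0^{\rm BP}\le\lambda+o(1)\quad\text{w.h.p.}\tag{5.4}$$

### 5.3. A scheme for Theorem 2

The stable directions are $\pm e_1$, of difficulty $1$, and $\pm e_2$, of difficulty $2$. Hence $\alpha=1$. Take $v_1=e_1$, $v_2=e_2$ and $v_3=(1,1)$. Rows parallel to $v_3$ cost nothing. The seeds for $e_1$ include $\{0\}$, $\{e_1\}$ and $\{2e_1\}$, and those for $e_2$ include $\{0,e_1\}$. We follow the growth pattern found in [6].

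First raise $m_1$ and $m_2$ to $\lceil1/q\rceil$, at cost $O(\ell/q)$. Then, in round $t=1,2,\dots$, perform two legs.

- Raise $m_2$ to $\lceil(t+1)/q\rceil$. This adds $1/q+O(1)$ horizontal rows. By (5.3), each costs at most $(\ell-3t)_++O(1)$.
- Raise $m_1$ to $\min(L,\lceil e^{3t}/q\rceil)$. This adds at most $e^{3t}/q$ vertical rows. Each fails to be helped with probability at most $(1-q)^{3(m_2-2\bar r)}\le e^{-3t}$. So the leg costs $O(1/q)$.

After $O(\ell)$ rounds we have $m_1=L$. Raising $m_2$ and then $m_3$ to $L$ costs $o(1)$. The total cost is $\ell^2/(6q)+O(\ell/q)$, so Theorem 5.1 gives
$$\log T_{\rm rel}\le\frac{\ell^2}{6q}+O\Big(\frac\ell q\Big).\tag{5.5}$$

## 6. Proof of the lower bounds

This section uses the reduction of [14, Section 2], the spanning and hierarchy methods of [1, 16], and crossing estimates in the spirit of [6, 7]. We prove the versions that we need. The new input is Lemma 3.5.

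### 6.1. Spanned sets

Call $x$ and $y$ *adjacent* if $x-y\in\mathcal V$. A finite connected set $C$ is *spanned* by $A$ if $[A\cap C]_C=C$. When $A$ is not mentioned, we mean $A=\omega$.

Let $C$ be spanned, with $|C|\ge2$. List its sites in an order of infection, with the initially infected ones first, and let $z$ be the last. Then the components of $C\setminus\{z\}$ are spanned. We call them the *children* of $C$. There are at most $|\mathcal V|$ of them, and each is adjacent to $z$.

Let $\Lambda=[-L^2,L^2]^2$. Let $\bar\rho$ be the probability that $\Lambda$ contains a spanned set of diameter at least $L$.

**Lemma 6.1.** *W.h.p., $\tau_0\ge q^{O(1)}/\bar\rho$ and $\tau_0^{\rm BP}\ge q^{O(1)}/\sqrt{\bar\rho}$.*

*Proof.* The event $\mathcal E=\{0\in[\omega\cap\Lambda]_\Lambda\}$ implies $\tau_0^{\rm BP}\le|\Lambda|$. So $\mu(\mathcal E)\to0$ by (1.2).

The KCM is in $\mathcal E$ at time $\tau_0$. Suppose it starts outside $\mathcal E$, and consider the update, at a site $z$, by which it first enters $\mathcal E$. A legal update farther than $w_0$ from the complement of $\Lambda$ does not change $[\omega\cap\Lambda]_\Lambda$. So $z$ is near the boundary of $\Lambda$.

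After the update, the component of $0$ in $[\omega\cap\Lambda]_\Lambda$ is spanned. It contains $z$, since otherwise it would have been spanned before the update. So the event defining $\bar\rho$ holds just after a clock ring in $\Lambda$. By stationarity, the expected number of such rings before time $t$ is $t|\Lambda|\bar\rho$. This proves the first claim.

If $\tau_0^{\rm BP}\le t$ and $\mathcal E$ fails, then $[-w_0t,w_0t]^2$ contains a spanned set of diameter at least $L^2$. Passing repeatedly to the child of largest diameter, we find one of diameter between $L$ and $L^2$. This has probability $O(t^2\bar\rho)$. ∎

### 6.2. Hierarchies

Fix $\mathcal N$ as in Section 3.3, and let $D(C)$ be the smallest polygon containing $C$. In the events below, all polygons are of this form for finite sets of sites $C$.

For $D\subset D'$ and $u\in\mathcal N$, define the strip $S_u=\{x\in D':\langle x,u\rangle>s_u(D)\}$. It is *crossed* if the closure of
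$$\{x:\langle x,u\rangle\le s_u(D)\}\cup(\omega\cap S_u)$$
contains a path from level at most $s_u(D)$ to level at least $s_u(D')$.

Let $\mathcal X(D,D')$ be the event that all the strips are crossed. It depends only on $D'\setminus D$. If $C$ is spanned and $\varnothing\neq C'\subset C$, then $\mathcal X(D(C'),D(C))$ occurs.

We assume that three objects are given.

- A *size* $p(D)$, which is either the perimeter or the height $s_{e_2}+s_{-e_2}$.
- A function $\Psi$ on polygons that is translation-invariant, increasing and subadditive under Minkowski sums, with $0\le\Psi\le\ell p$.
- A class of *admissible* polygons of diameter less than $L$, which contains the single sites.

We call $C$ admissible if $D(C)$ is, and we write $p(C)$ and $\Psi(C)$ for the values at $D(C)$.

**Lemma 6.2.** *Suppose that there is $\varepsilon>0$ such that, uniformly over admissible $D'$ and $D\subset D'$ with $p(D')-p(D)\le wT$,*
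$$\mu(\mathcal X(D,D'))\le\exp\big(\Psi(D)-\Psi(D')-\varepsilon(p(D')-p(D))+o(T)\big).\tag{6.1}$$
*Then, for every $D$, the probability that $D=D(C)$ for some minimal non-admissible spanned set $C$ is at most $e^{-\Psi(D)+O(\ell T)}$.*

*Proof.* Suppose that $C'$ is the union of a site $z$ and at most $|\mathcal V|$ sets $C_i$ adjacent to $z$. Then $D(C')$ fits in a translate of the Minkowski sum of the $D(C_i)$ and a bounded polygon. Hence
$$p(C')\le\sum_ip(C_i)+O(1),\qquad\Psi(C')\le\sum_i\Psi(C_i)+O(\ell).\tag{6.2}$$

Let $\mathcal I_n(D)$ be the following increasing event: some $A\subset\omega$ spans a set $C$ with $|C|\le n$ and $D(C)=D$, such that all subsets of $C$ spanned by $A$ are admissible. Call a set *large* if its size is at least $T$. We show by induction on $n$ that
$$\mu(\mathcal I_n(D))\le e^{-\Psi(D)-\varepsilon T/2}\qquad\text{for all large }D.\tag{6.3}$$
All union bounds below have $q^{-O(1)}=e^{o(T)}$ terms.

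If $p(D)\le wT$, then $\mathcal X(\{x\},D)$ occurs for some site $x\in D$, and (6.3) follows from (6.1).

Otherwise, start from $C'=C$. As long as $p(C)-p(C')<T$ and $C'$ has exactly one large child, replace $C'$ by that child. By (6.2), a set with $p(C')>(w-1)T$ has a large child. So the procedure stops in one of two ways.

*Case 1: $C'$ is large and $T\le p(C)-p(C')\le wT$.* The independent events $\mathcal I_{n-1}(D(C'))$ and $\mathcal X(D(C'),D)$ both occur. By induction and (6.1), this case has probability at most $e^{-\Psi(D)-3\varepsilon T/2+o(T)}$.

*Case 2: $p(C)-p(C')<T$ and $C'$ has at least two large children $C_i$.* Let $C''$ be their union together with the removed site $z$. The other children are not large, so $p(C)-p(C'')\le wT$. The events $\mathcal I_{n-1}(D(C_i))$ occur disjointly, and they are independent of $\mathcal X(D(C''),D)$. By the BK inequality, induction, (6.1) and (6.2), this case has probability at most $e^{-\Psi(D)-\varepsilon T+o(T)}$.

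This proves (6.3). Finally, let $C$ be a minimal non-admissible spanned set. Apply the BK inequality and (6.3) to its large children. Each other child has $\Psi\le\ell T$, so (6.2) completes the proof. ∎

In the next two subsections, the *clusters* of a strip $S_u$ are the components of $\omega\cap S_u$ when sites within distance $T^3$ are linked. The number of linked sets of $j$ sites containing a given site is at most $\ell^{O(j)}$. We write $\mathbb H^j=\{x:\langle x,u\rangle<j\}$.

### 6.3. Proof of Theorem 1

Take $\mathcal N=\{\pm u_1,\dots,\pm u_d\}$ and $p=\operatorname{per}$. Fix $\varepsilon_0\in(0,1)$ and $\theta_-<\theta_+$. Choose $\delta>0$ such that $h_u(\delta)\ge\sigma_u(\theta_+)$ for all $u$. Implicit constants may now depend on these choices. The truncated function $\tilde h_u(x)=h_u(\max(x,\delta))$ satisfies
$$\tilde h_u(x)\ge\sigma_u(\theta)-\theta x\qquad\text{for all }x\ge0\text{ and }\theta\le\theta_+.\tag{6.4}$$

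A *growth path* is a non-decreasing family of polygons, starting from a point, along which the $s_u$ are continuous and piecewise linear. Its *work* is $\int\sum_u\tilde h_u(m_u)\,ds_u$. Let $\Phi(D)$ be the infimum of the work over growth paths that end in a superset of $D$. Clearly $\Phi$ is translation-invariant and increasing, and $\Phi=O(p)$.

**Lemma 6.3.** *(a) $\Phi(D+D')\le\Phi(D)+\Phi(D')$.*

*(b) If $D\subset D'$ and $D^t=(1-t)D+tD'$, then*
$$\Phi(D')-\Phi(D)\le\sum_u\big(s_u(D')-s_u(D)\big)\int_0^1\tilde h_u(m_u(D^t))\,dt .$$

*(c) If $p(D)\ge p(K_{\theta_-})$, then $\Phi(D)\ge2\lambda-\operatorname{err}(\theta_-)-\operatorname{err}(\theta_+)$.*

*Proof.* (a) Follow a path to some $E\supset D$. Then follow the Minkowski sum of $E$ with a path for $D'$, translated so as to start at the origin. Adding $E$ only lengthens sides, and $\tilde h_u$ is non-increasing.

(b) Follow a path to some $E\supset D$. Then follow the smallest polygon containing $E\cup D^t$, as $t$ goes from $0$ to $1$. Its $s_u$ increases only while it equals $s_u(D^t)$. At such times its side with normal $u$ contains the corresponding side of $D^t$.

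(c) Given a path, let $D_\theta$ be the first polygon on it with perimeter $p(K_\theta)$. By (6.4) and (3.5), the work between $D_{\theta_{j-1}}$ and $D_{\theta_j}$ is at least $G(\theta_j,D_{\theta_j})-G(\theta_j,D_{\theta_{j-1}})$. Now apply Lemma 3.5. ∎

Set $\Psi(D)=(1-\varepsilon_0)q^{-\alpha}\Phi(q^\alpha D)$. Call $D$ admissible if $p(D)<q^{-\alpha}p(K_{\theta_-})$.

**Lemma 6.4.** *Let $D\subset D'$ be as in (6.1), and put $n_u=s_u(D')-s_u(D)$. Then, uniformly,*
$$\mu(\mathcal X(D,D'))\le\exp\Big(-\sum_un_u\,\tilde h_u(q^\alpha m_u(D))+o(T)\Big).$$

*Proof.* We have $n_u=O(T)$, and $S_u$ lies within distance $O(T)$ of the side of $D$ with normal $u$. Let $E$ be the set of sites belonging to more than one strip. Opposite strips are disjoint, so $|E|=O(T^2)$.

*Big clusters.* Call a cluster *big* if it has more than $\alpha$ sites, and put $T'=T/\sqrt\ell$. For $j>\alpha$, the expected number of infected linked sets of $j$ sites in $S_u$ is at most
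$$q^{j-\alpha}\ell^{O(j)}\le q^{j/(\alpha+2)}.$$
Summing over the possible sequences of sizes, the big clusters of $S_u$ have at least $T'$ sites in total with probability at most $q^{cT'}=e^{-cT\sqrt\ell}$. The event $|\omega\cap E|\ge T'$ obeys the same bound. The estimate we are proving is at least $e^{-O(T)}$, so we may assume that none of these events occurs.

*Most levels are served.* Let $A^*$ be the union of the big clusters of $S_u$. By Lemma 3.1(a), $[A^*]$ meets $O(T')$ levels and lies within distance $O(T')$ of $A^*$. Say that a set *serves* level $j$ if it equals $y+H$, where $H$ is a helping set for $u$ and $y$ has level $j$.

Suppose that a level $j>s_u(D)$ is served by no subset of $\omega\cap S_u$, and differs by more than $w$ from every level met by $[A^*]$. Consider the union of $\mathbb H^j$, $[A^*]$, and the sets $[\mathbb H^j\cup A]$ over all clusters $A$ that are not big.

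By Lemma 3.1(b), each $[\mathbb H^j\cup A]\setminus\mathbb H^j$ consists of $O(1)$ sites, all close to $A$. These pieces are far from each other and from $[A^*]$. Moreover, $[A^*]\setminus\mathbb H^j$ is at distance more than $2w_0$ from $\mathbb H^j$. So the union is closed, and a path in it starting from $\mathbb H^j$ reaches at most level $j+O(1)$.

It follows that if $S_u$ is crossed, then all but $O(T')$ of its levels are served by subsets of $\omega\cap S_u$. Discarding $O(T')$ further levels, we may use only subsets of $\omega\cap S_u\setminus E$. The resulting events are independent for different $u$.

*The probability of serving.* Fix $b\in\mathbb N$ and $x\ge\max(\delta,q^\alpha m_u(D))$. In $S_u$, form groups of $b$ consecutive levels separated by gaps of $w$ levels. Different groups are served independently. By Lemma 3.4, each is completely served with probability at most $2e^{-bh_u(x)}$.

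There are $e^{o(T)}$ ways to choose the $O(T')$ exceptional groups. So the event for $u$ has probability at most
$$e^{o(T)}\big(2e^{-bh_u(x)}\big)^{n_u/(b+w)}.$$
To finish, take $x$ in a fine finite grid, take $b$ large, and use the continuity of $h_u$. ∎

We have $m_u(D^t)=m_u(D)+O(T)$. So Lemma 6.3(b) gives
$$\Psi(D')-\Psi(D)\le(1-\varepsilon_0)\sum_un_u\,\tilde h_u(q^\alpha m_u(D))+o(T).$$
On admissible polygons, $\tilde h_u(q^\alpha m_u)$ is bounded below by a positive constant. Hence Lemma 6.4 implies (6.1).

A spanned set of diameter at least $L$ contains a minimal non-admissible spanned set. By Lemma 6.2, Lemma 6.3(c) and a union bound,
$$q^\alpha\log(1/\bar\rho)\ge(1-\varepsilon_0)\big(2\lambda-\operatorname{err}(\theta_-)-\operatorname{err}(\theta_+)\big)-o(1).$$
The parameters are arbitrary. So Lemma 6.1 gives, w.h.p.,
$$q^\alpha\log\tau_0\ge2\lambda-o(1),\qquad q^\alpha\log\tau_0^{\rm BP}\ge\lambda-o(1).$$
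Together with (5.4) and (1.1), this proves Theorem 1. ∎

### 6.4. Proof of Theorem 2

Take $\mathcal N=\{\pm e_1,\pm e_2\}$, so that polygons are rectangles, and let $p$ be the height. Fix $\varepsilon_0\in(0,1)$ and set
$$y_*=\frac{(1-\varepsilon_0)\ell}{3q},\qquad W(y)=\frac{\ell^3e^{3qy}}q,\qquad\Psi(D)=\int_0^{p(D)}\big((1-\varepsilon_0)\ell-3qy\big)_+\,dy.$$
As a function of the height, $\Psi$ is concave, so it is subadditive. Call $D$ admissible if $p(D)<y_*$ and $D$ has at most $W(p(D))$ columns.

**Crossings.** We check (6.1). Let $u=e_2$, and number the levels of $S_u$ as $1,\dots,n$, where $n\le wT$. We claim that if $S_u$ is crossed, then
$$\sum_{A\text{ cluster}}(|A|-1)\ge n-1.\tag{6.5}$$
We may assume that every cluster has fewer than $T^2$ sites. By Lemma 3.1(a), the closures of different clusters are then far apart.

We use two elementary facts about this model. First, a level containing no infection never gains one. Second, if $\mathbb H^j$ is infected and level $j$ gains an infection, then that level has two infections within distance $2$ of each other, and so it fills completely.

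Say that a cluster $A$ *serves* $j$ if $[\mathbb H^j\cup A]$ contains level $j$. In that case $A$ has a site at level $j$, and at least two sites at levels $\ge j$. If $A$ does not serve $j$, then $[\mathbb H^j\cup A]=\mathbb H^j\cup[A\setminus\mathbb H^j]$.

Let $j^*$ be the first level served by no cluster, or $n+1$ if there is none. If $j^*\le n$, then the crossing path goes from level $j^*$ to level $n$ inside the closure of a single cluster. That cluster therefore has a site at each of these levels. Assign to it the levels $j^*,\dots,n-1$. Assign each level $j<j^*$ to a cluster that serves it. Every cluster has more sites than assigned levels, which proves (6.5).

Put $W=W(p(D'))$, and note that $qW\ge1$. For $j\ge2$, the expected number of infected linked sets of $j$ sites in $S_u$ is at most
$$Wq^j\ell^{O(j)}\le z^{j-1},\qquad\text{where }z=q^2W\ell^{O(1)}=qe^{3qp(D')}\ell^{O(1)}=o(1).$$
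Summing over sequences of sizes, (6.5) has probability at most $2(2z)^{n-1}$. The strips for $e_2$ and $-e_2$ are independent, so
$$\mu(\mathcal X(D,D'))\le\exp\Big(-\big(\ell-3qp(D')-O(\log\ell)\big)\big(p(D')-p(D)\big)+O(\ell)\Big).$$
This gives (6.1) with $\varepsilon=1$.

**Conclusion.** Let $D$ be the rectangle of a minimal non-admissible spanned set. If $p(D)\ge y_*$, then Lemma 6.2 applies with $\Psi(D)=(1-\varepsilon_0)^2\ell^2/(6q)$.

Otherwise $D$ has more than $W(p(D))$ columns. Three consecutive columns of $D$ without an infection would never gain one, and a connected set cannot jump over them. So every such triple contains an infection. This has probability at most
$$\exp\big(-c\,W(p(D))\,e^{-3qp(D)}\big)=e^{-c\ell^3/q}.$$

Since $\varepsilon_0$ is arbitrary, a union bound gives $\log(1/\bar\rho)\ge(1/6-o(1))\ell^2/q$. Theorem 2 now follows from Lemma 6.1, (5.5) and (1.1). ∎

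## 7. Open problems

The first question concerns isotropic families that are not symmetric. For them (4.7) can fail, because helping sets behind a droplet may be rarer than those in front of it. We do not know whether $\tau_0=(\tau_0^{\rm BP})^{2+o(1)}$ still holds. Sharp constants are also open for non-voracious families, and for the semi-directed and rooted classes of [10, 11].

For a general symmetric unbalanced family, Theorem 5.1 gives an upper bound from any scheme. What is missing is a matching bootstrap percolation estimate. The argument of Section 6.4 does not extend directly, because a thin chain of infections may cross a strip more cheaply than a growing droplet does.

Finally, we have not treated [15, Conjecture 5.9] in dimension three and higher.

## Appendix

*Proof of Lemma 3.3.* The argument combines bisection, as in [9], with the reversal of computations from [3].

A *legal path* is a sequence of configurations in which consecutive terms are equal, or differ at one site of $X$ whose constraint is satisfied. A legal path remains legal if it is reversed, or if a fixed set is added to all its terms.

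Partition $X$ into classes according to $\lfloor\langle x,v^\perp\rangle/w\rfloor$. Each class has $O(1)$ sites, and the constraint at a site involves only its own class and the two neighbouring ones. For an interval $I$ of indices, let $X_I$ be the union of the corresponding classes.

Let $s(n)$ be the least integer with the following property. Whenever $|I|\le n$ and $x\in[A]_{X_I}$, there is a legal path from $A$ to $A\cup\{x\}$ whose terms contain $A$ and at most $s(n)$ other sites. Then $s(0)=0$, and we claim that
$$s(n)\le s(\lfloor n/2\rfloor)+O(1).$$

Removing the middle index splits $I$ into two halves. Fix an order of infections in $X_I$ that leads to $x$. Let $z_1,\dots,z_{t-1}$ be the sites of the middle class infected before $x$, in order, and let $z_t=x$. Note that $t=O(1)$.

Suppose that we have reached $A_j=A\cup\{z_1,\dots,z_{j-1}\}$. Every site of the rule that infects $z_j$ belongs to $[A_j]_{X_{I'}}$ for one of the two halves $I'$. Add these $O(1)$ sites one after another, using the definition of $s(\lfloor n/2\rfloor)$. Then add $z_j$, and run the preceding additions backwards while keeping $z_j$. This reaches $A_{j+1}$. Once $x$ has been added, run the whole path backwards while keeping $x$. The claim follows.

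Since $|X|\le q^{-O(1)}$, we conclude using Lemma 3.2 that for each $\omega\in\mathcal O_r(B)$ there is a legal path from $\omega\cup Z$ to $\omega\cup Z\cup Y$. Its terms contain $\omega\cup Z$ and at most $s=O(\ell)$ other sites.

After erasing loops, the path has length at most $(|X|+1)^s$. Each configuration lies on the paths of at most $(|X|+1)^s$ starting points. Each such starting point is at most $q^{-s}$ times as likely as that configuration. The Cauchy–Schwarz inequality along the paths now gives the lemma, with constant $(|X|/q)^{O(s)}=e^{O(\ell^2)}$. ∎
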